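# Spin waves of the Villain model in a random medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Villain model on $\mathbb Z^d$, $d\ge3$, at low temperature, when the couplings vary from edge to edge with bounded contrast. In every such medium, we show that the transverse two-point function is comparable to $|x-y|^{2-d}$ and that the truncated longitudinal one decays faster by a power. In a stationary ergodic medium, we obtain the almost sure pointwise asymptotics of the two-point function. We also prove that the transverse spins converge to a Gaussian free field with a deterministic stiffness matrix. The contrast need not be small, and no mixing or symmetry of the medium is assumed.

**Key words:** Villain model, spin waves, Goldstone mode, vortices, quenched disorder, stochastic homogenization, Gaussian free field.

**AMS Subject classification:** 82B20, 82B44, 60K37, 35B27.

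## 1 Introduction

We consider a lattice of planar spins whose couplings change from edge to edge, as in a disordered magnet or an array of Josephson junctions. In dimension $d\ge3$ and at low temperature the spins order, and we investigate their fluctuations around the ordered direction. Spin-wave theory predicts that these are described at large distances by a Gaussian free field with a deterministic stiffness. We prove this prediction for the Villain interaction [23], in almost every realization of a stationary ergodic medium.

To see where the difficulty lies, let us first look at the harmonic approximation. There the angles are real Gaussian variables with energy $\frac12\sum_eJ_e(\nabla\theta(e))^2$. Their covariance is the Green function $G$ of the conductances $J_e$, and
$$\langle\sin\theta_x\sin\theta_y\rangle=m_xm_y\sinh G(x,y),\qquad m_x=\langle\cos\theta_x\rangle. \tag{1.1}$$
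Elliptic regularity and stochastic homogenization then give the behavior at large distances. The true energy, however, is periodic and not convex, and vortices occur with positive density at every positive temperature. They are polarized by the spin waves and enter the correlations at the same order $|x-y|^{2-d}$ as $G$. So the vortex gas has to be homogenized together with the medium.

For constant couplings, long-range order of rotators follows from the infrared bound of Fröhlich, Simon and Spencer [12]. An infrared bound for Villain-type interactions is given in [16], and a proof of order by duality in [13]. Order in inhomogeneous media is established in [7, 11, 14]. Finer results concern homogeneous systems: see [2] for correlations of $N$-vector models, and [21] for a Gaussian limit when the temperature vanishes with the mesh. The closest work is that of Dario and Wu [8]. Using quantitative homogenization, they prove that the two-point function of the homogeneous low-temperature Villain model equals $c_0+c_1|x|^{2-d}$, up to a smaller power of $|x|$. To our knowledge, neither these asymptotics nor the Gaussian limit was known in a random medium in dimension $d\ge3$. In a general ergodic medium, reflection positivity is lost and homogenization has no rate.

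Our proof starts from a known device. Part of the vortex energy is kept as a core energy, and the vortices are summed by a cluster expansion into a small smooth potential. This goes back to [13], and we use it in the form developed in [3, 8]. We expand the resulting Helffer–Sjöstrand formula [17, 20] in a Neumann series. Such series were estimated in weighted spaces, at small contrast, by Conlon and Spencer [6]. Here we expand around the inhomogeneous operator itself, in a matrix norm adapted to the two points $x$ and $y$. The De Giorgi–Nash–Moser exponent leaves enough room to sum the series without losing a power of $|x-y|$. After this, qualitative homogenization is sufficient.

Section 2 describes the model and Section 3 states the results. Section 4 constructs a real-valued phase and computes its characteristic function. Section 5 proves the estimates that hold in every medium, and Section 6 treats ergodic media. Section 7 concludes. Auxiliary results of Sections 4 and 6 are proved in Appendices A and B.

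## 2 The Villain model in an inhomogeneous medium and scaling

### 2.1 The Gibbs state

Let $d\ge3$. The edge set is $\mathcal E=\mathbb Z^d\times\{1,\dots,d\}$, and $\nabla u(x,i)=u(x+e_i)-u(x)$. The adjoint of $\nabla$ is $\nabla^*$. A function on $\mathcal E$ is called a flow. The edge $(x,i)$ is located at $x$, and $B(x,R)$ denotes the vertices, or the edges, within distance $R$ of $x$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $\ell^2$ product and norm, $\|\cdot\|_S$ for the $\ell^2$ norm on a set $S$, and $\|\cdot\|_q$ for the $\ell^q$ norm.

We fix $\Lambda\ge1$ and consider couplings such that
$$\beta\le J_e\le\Lambda\beta,\qquad e\in\mathcal E. \tag{2.1}$$
Let $Q_L=(-L,L)^d$, let $V_L=Q_L\cap\mathbb Z^d$, and let $\mathcal E_L$ be the set of edges with an endpoint in $V_L$. The Villain measure $\langle\cdot\rangle_L$ on $[-\pi,\pi)^{V_L}$, with $\theta=0$ outside $V_L$, has density proportional to
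$$\sum_{k\in\mathbb Z^{\mathcal E_L}}\exp\Big(-\frac12\sum_{e\in\mathcal E_L}J_e\big(\nabla\theta(e)-2\pi k(e)\big)^2\Big). \tag{2.2}$$
Ginibre's inequality [15] applies, since the Villain weight is a limit of chains of cosine interactions (see [1]). It states that, for integer-valued $\rho$, the expectation of $\cos(\rho,\theta)$ decreases when the box grows. Hence the measures converge to a state $\langle\cdot\rangle$ which does not depend on the exhausting boxes. We set $m_x=\langle\cos\theta_x\rangle$ and $m_x^L=\langle\cos\theta_x\rangle_L$.

### 2.2 Random media and scaling

We call the medium ergodic if $J$ is random, satisfies (2.1), and has a law which is invariant and ergodic under the translations of $\mathbb Z^d$. Then $(m_x)$ is a stationary field, and we denote its mean by $\bar m$. The brackets $\langle\cdot\rangle$ always refer to a fixed realization of $J$. For a test function $\varphi$ on $\mathbb R^d$, we put
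$$\varphi_N(x)=N^{-(d+2)/2}\varphi(x/N).$$

## 3 Main result

### 3.1 Preliminaries

The letters $K$ and $c$ denote positive constants that depend only on $d$ and $\Lambda$. We always assume that $\beta\ge\beta_0(d,\Lambda)$ is large, and we set $\nu=(d-2)/2$.

Let $G_L$ be the Green function of $\nabla^*J\nabla$ in $V_L$ with zero boundary values. It increases to the Green function $G$ of $\mathbb Z^d$. Let $\Pi_L$ be the orthogonal projection onto gradients of functions supported in $V_L$, and let $T_L=\nabla G_L\nabla^*$. The flow $w=T_Lf$ is the element of the range of $\Pi_L$ such that $\Pi_LJw=\Pi_Lf$. Therefore
$$T_L=\frac1{\Lambda\beta}\sum_{n\ge0}\Big(\Pi_L\Big(1-\frac J{\Lambda\beta}\Big)\Big)^n\Pi_L,\qquad\|T_L\|\le\frac1\beta. \tag{3.1}$$

**Proposition 3.1 (Elliptic estimates).** *There are $\alpha\in(0,1)$ and $q>2$, depending only on $d$ and $\Lambda$, with the following properties.*

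*(i) $c(1+|x-y|)^{2-d}\le\beta G(x,y)\le K(1+|x-y|)^{2-d}$.*

*(ii) If $\nabla^*J\nabla u=0$ in $B(x,R/2)$, then for $|x-x'|\le R/8$ and $1\le R'\le R$,*
$$|u(x)-u(x')|\le K\Big(\frac{|x-x'|}R\Big)^\alpha R^{-\nu}\|\nabla u\|_{B(x,R)}, \tag{3.2}$$
$$\|\nabla u\|_{B(x,R')}\le K\Big(\frac{R'}R\Big)^{\nu+\alpha}\|\nabla u\|_{B(x,R)}. \tag{3.3}$$

*(iii) The norm of $T_L$ on $\ell^q$ is at most $K/\beta$.*

These facts are classical. Part (i) follows from the Gaussian heat kernel bounds of [10]. Estimate (3.2) is the Hölder estimate of [9] combined with the mean value and Poincaré inequalities. Estimate (3.3) follows from it by Caccioppoli's inequality. Part (iii) is Meyers' estimate. Indeed, $\Pi_L$ is bounded on $\ell^4$ uniformly in $L$ [4]. By interpolation its $\ell^q$ norm is close to $1$ when $q$ is close to $2$, and (3.1) then converges on $\ell^q$.

For a positive definite matrix $\kappa$, let $G_\kappa$ be the Green function of $-\nabla\cdot\kappa\nabla$ on $\mathbb R^d$. It is a positive multiple of $(x\cdot\kappa^{-1}x)^{1-d/2}$. In an ergodic medium, $\kappa_0$ denotes the usual homogenized matrix of the conductances $J$ [19]. It is characterized by $(\varphi_N,G\varphi_N)\to(\varphi,G_{\kappa_0}*\varphi)$.

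### 3.2 Statement and comments

**Theorem 3.2 (Arbitrary media).** *Let $d\ge3$ and $\Lambda\ge1$. There are $\beta_0,\varepsilon,c,K>0$ such that the following holds for $\beta\ge\beta_0$ and every $J$ satisfying (2.1). For all $x,y$, we have $m_x\ge1/2$ and*
$$\big|\langle\sin\theta_x\sin\theta_y\rangle-m_xm_y\sinh G(x,y)\big|\le e^{-c\beta}G(x,y), \tag{3.4}$$
$$\big|\langle\cos\theta_x\cos\theta_y\rangle-m_xm_y\big|\le K(1+|x-y|)^{2-d-\varepsilon}. \tag{3.5}$$

**Theorem 3.3 (Quenched spin waves).** *Assume in addition that the medium is ergodic. There is a deterministic symmetric matrix $\kappa$, with $(1-e^{-c\beta})\kappa_0\le\kappa\le\kappa_0$, such that the following holds for almost every $J$.*

*(i) For every $M$, as $|x-y|\to\infty$ with $|x|+|y|\le M|x-y|$,*
$$\langle\sin\theta_x\sin\theta_y\rangle=m_xm_y\,G_\kappa(x-y)\,(1+o(1)),$$
$$\langle\cos(\theta_x-\theta_y)\rangle=m_xm_y\big[1+G_\kappa(x-y)(1+o(1))\big].$$

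*(ii) For every real $\varphi\in C_c^\infty(\mathbb R^d)$, the law of $\sum_x\varphi_N(x)\sin\theta_x$ under $\langle\cdot\rangle$ converges to the centered Gaussian law with variance*
$$\bar m^2\iint\varphi(X)\,G_\kappa(X-Y)\,\varphi(Y)\,dX\,dY.$$

Estimate (3.4) says that the harmonic formula (1.1) holds with an exponentially small relative error, uniformly in the distance and in the medium. In particular, the transverse correlation is bounded above and below by multiples of $\beta^{-1}(1+|x-y|)^{2-d}$.

By linearity, Theorem 3.3 (ii) gives joint convergence for several test functions, so the limit is a Gaussian free field. By (3.5), the centered longitudinal field vanishes in the same scaling. In (i), the disorder survives only through the local magnetizations.

The theorem covers independent, periodic and quasiperiodic couplings, with an arbitrary contrast $\Lambda$. For constant couplings, it recovers the leading term of [8]. The algebraic error term of [8] is not part of our statement.

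## 4 The unwrapped phase

### 4.1 Vortices

We identify edges, plaquettes and higher cells with open cells of $\mathbb R^d$. A $1$-form is a flow, a $2$-form is a function of oriented plaquettes, and $\operatorname{curl}$ is the exterior derivative of $1$-forms. Two plaquettes are adjacent if they are faces of a common $3$-cell.

A *vortex* is a nonzero closed integer $2$-form $\gamma$ with finite connected support. We write $|\gamma|=\|\gamma\|_1$. Let $\Omega_L$ be the set of closed integer $2$-forms supported in $Q_L$. The connected components of an element of $\Omega_L$ are closed, so they are vortices.

**Lemma 4.1 (Local primitives).** *(i) Each vortex $\gamma$ has an integer primitive $k_\gamma$, with $\operatorname{curl}k_\gamma=\gamma$ and $\|k_\gamma\|_\infty\le d|\gamma|$. It is supported in the smallest open lattice box that contains the support of $\gamma$. The map $\gamma\mapsto k_\gamma$ is odd and commutes with translations.*

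*(ii) If $k\in\mathbb Z^{\mathcal E_L}$ and $\operatorname{curl}k=0$, then $k=\nabla n$ for a unique $n\in\mathbb Z^{V_L}$.*

The proof is in Appendix A.1. For $\omega\in\Omega_L$, let $k_\omega$ be the sum of the $k_\gamma$ over the components of $\omega$. By the lemma, each $k\in\mathbb Z^{\mathcal E_L}$ is uniquely written $k=k_\omega-\nabla n$.

**Definition 4.2 (Unwrapped phase).** *Regard the summand in (2.2) as a joint density for $(\theta,k)$. The unwrapped phase is $\vartheta=\theta+2\pi n$.*

So $\vartheta=\theta$ modulo $2\pi$, and the pair $(\vartheta,\omega)\in\mathbb R^{V_L}\times\Omega_L$ has density proportional to
$$\exp\Big(-\frac12\sum_eJ_e\big(\nabla\vartheta(e)-2\pi k_\omega(e)\big)^2\Big). \tag{4.1}$$
Its law is even. We denote the covariance of $\vartheta$ by $\Gamma_L$.

The next lemma sums the vortices. It is proved in Appendix A.2. From now on, $\delta=e^{-\pi^2\beta/(8d)}$.

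**Lemma 4.3 (Vortex potential).** *There is a smooth, real and even function $U_L$ on $\mathbb R^{\mathcal E_L}$ such that*
$$e^{U_L(\eta)}=\sum_{\omega\in\Omega_L}\exp\Big(-\frac{\pi^2\beta}{2d}\|\omega\|^2+2\pi i(k_\omega,\eta)\Big). \tag{4.2}$$
*Its gradient and Hessian satisfy $|U'_{L,e}|\le\delta$ and*
$$|U''_{L,ee'}(\eta)|\le\delta e^{-|e-e'|},\qquad|U''_{L,ee'}(\eta)-U''_{L,ee'}(\tilde\eta)|\le\delta e^{-|e-e'|}\|\eta-\tilde\eta\|_\infty. \tag{4.3}$$
*As $L\to\infty$, each entry of $U_L'$ and $U_L''$ converges uniformly on $\mathbb R^{\mathcal E}$. The limits $U'$ and $U''$ commute with translations.*

### 4.2 The characteristic function

We introduce two operators on flows supported in $\mathcal E_L$, both extended by zero:
$$D_L=\frac\beta{4d}\,1_{\mathcal E_L}\operatorname{curl}^*\operatorname{curl}\,1_{\mathcal E_L},\qquad C_L=J-JT_LJ-D_L.$$
Since $\|\operatorname{curl}\|^2\le4d$, we have
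$$(k,(J-JT_LJ)k)=\min_{u\in\mathbb R^{V_L}}\sum_eJ_e\big(k(e)-\nabla u(e)\big)^2\ge(k,D_Lk).$$
Thus $0\le C_L\le\Lambda\beta$. Moreover, $C_L$ vanishes on the range of $\Pi_L$. Let $\xi_L$ be a centered Gaussian flow with covariance $C_L$, and set
$$F_L(b)=\log\mathsf E\,e^{U_L(\xi_L+b)},\qquad j_\rho=J\nabla G_L\rho.$$
The function $F_L$ is even. The flow $j_\rho$ is the electric current generated by the source $\rho$. For a unit source at $x$, we write $j_x$.

**Proposition 4.4 (Characteristic function).** *For every real $\rho$,*
$$\log\langle e^{i(\rho,\vartheta)}\rangle_L=-\tfrac12(\rho,G_L\rho)+F_L(j_\rho)-F_L(0). \tag{4.4}$$
*Consequently,*
$$(\rho',\Gamma_L\rho)=(\rho',G_L\rho)-(j_{\rho'},F_L''(0)j_\rho). \tag{4.5}$$
*Moreover, $\Gamma_L\ge G_L$ as quadratic forms.*

**Proof.** By (4.1), given $\omega$, the field $\vartheta$ is Gaussian with covariance $G_L$ and mean $2\pi G_L\nabla^*Jk_\omega$. This gives $\Gamma_L\ge G_L$, and the conditional characteristic function is
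$$\exp\big(-\tfrac12(\rho,G_L\rho)+2\pi i(k_\omega,j_\rho)\big).$$
The marginal weight of $\omega$ is
$$e^{-2\pi^2(k_\omega,(C_L+D_L)k_\omega)}=e^{-\pi^2\beta\|\omega\|^2/(2d)}\;\mathsf E\,e^{2\pi i(k_\omega,\xi_L)}.$$
Summing over $\omega$ with (4.2) gives (4.4). Differentiating twice gives (4.5). ∎

### 4.3 The Hessian of the vortex free energy

Let $(\zeta_t(e))_{t\in\mathbb R}$, $e\in\mathcal E$, be independent stationary Ornstein–Uhlenbeck processes, with $d\zeta=-\zeta\,dt+\sqrt2\,dW$. We realize them on their canonical space $\mathcal N$, with expectation $\mathsf E$ and time shifts $S_t$. We take $\xi_L=C_L^{1/2}\zeta_0$. For a random variable $f$ on $\mathcal N$, define
$$\mathcal Rf=\int_0^\infty e^{-s}f\circ S_{-s}\,ds.$$
This operator is a contraction of $L^2$ and of $L^\infty$, for variables with values in any normed space. It preserves expectations and commutes with deterministic matrices.

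**Proposition 4.5 (Series for the Hessian).** *The equation*
$$\eta=b+\xi_L+\mathcal RC_LU_L'(\eta) \tag{4.6}$$
*has a unique solution $\eta_L^b$ such that $\eta_L^b-\xi_L$ is bounded. With $H=U_L''(\eta_L^b)$, we have for every deterministic flow $f$*
$$F_L''(b)f=\sum_{n\ge0}\mathsf E\big[H(\mathcal RC_LH)^nf\big]. \tag{4.7}$$
*Furthermore:*

*(i) Let $|\!|\!|\cdot|\!|\!|$ be a submultiplicative matrix norm. If $|\!|\!|U_L''(\eta)|\!|\!|\le a$ for all $\eta$ and $a\,|\!|\!|C_L|\!|\!|\le1/2$, then $|\!|\!|F_L''(b)|\!|\!|\le2a$ for all $b$.*

*(ii) $\|F_L''(b)\|\le K\delta$ and $\|F_L''(b)-F_L''(0)\|\le K\delta\|b\|_q$.*

**Proof.** By (4.3), the map $\eta\mapsto C_LU_L'(\eta)$ is $K\beta\delta$-Lipschitz on $\ell^2$, and $K\beta\delta\le1/2$. The contraction principle gives $\eta^b_L$, as a function of the past of $\zeta$. By the implicit function theorem it is differentiable in $b$. Its derivative $v$ in the direction $f$ solves $v=f+\mathcal RC_LHv$.

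Put $Y=\zeta_0+\mathcal RC_L^{1/2}U_L'(\eta^b_L)$, restricted to $\mathcal E_L$. Then $\eta^b_L=b+C_L^{1/2}Y$. The process $Y\circ S_t$ is an adapted stationary solution of
$$dY=-\mathcal V'(Y)\,dt+\sqrt2\,dW,\qquad\mathcal V(Y)=\tfrac12\|Y\|^2-U_L(b+C_L^{1/2}Y). \tag{4.8}$$
Since $\mathcal V''\ge1/2$, the only invariant law has density proportional to $e^{-\mathcal V}$. Hence $F_L'(b)=\mathsf E\,U_L'(\eta^b_L)$. Differentiating in $b$ gives (4.7).

The $n$-th term of (4.7) is an average of matrices of the form
$$U_L''(\eta_0)\,C_L\,U_L''(\eta_1)\cdots C_L\,U_L''(\eta_n).$$
This proves (i) and the first bound in (ii). By Proposition 3.1 (iii), the map $C_LU_L'$ is also $\frac12$-Lipschitz on $\ell^q$. So
$$\|\eta^b_L-\eta^0_L\|_\infty\le\|\eta^b_L-\eta^0_L\|_q\le2\|b\|_q.$$
The second bound in (ii) follows from (4.3), by changing the factors in (4.7) one at a time. ∎

## 5 Pointwise estimates

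In this section $J$ is any medium satisfying (2.1). We fix $x,y$, put $r=1+|x-y|$, and take $L$ so large that $B(x,10r)\subset V_L$. We write $F$ for $F_L$.

### 5.1 The interaction of two sources

The following lemma is the central estimate. It shows that the vortices act on a pair of sources mainly at the scale of their distance.

**Lemma 5.1 (Two-source estimate).** *Let $b,b'$ be flows with $|b|\le|j_x|$ and $|b'|\le|j_y|$ on every edge. Then, for every flow $a$,*
$$|(b,F''(a)b')|\le K\delta\,r^{2-d}. \tag{5.1}$$
*If $b$ is supported in $B(x,R)$ or $b'$ in $B(y,R)$, with $R\ge1$, the right-hand side can be multiplied by $(R/r)^{\alpha/4}$.*

**Proof.** *Step 1: the currents.* We have
$$\|j_x\|\le K,\qquad\|j_x\|_{B(x,R)^c}\le KR^{-\nu}\quad(R\ge1). \tag{5.2}$$
The first bound follows from $\|j_x\|^2\le\Lambda\beta G_L(x,x)$. For the second, we may take $R\ge2$. The function $u=G_L(\cdot,x)$ is at most $t=K\beta^{-1}R^{2-d}$ at both ends of every edge outside $B(x,R)$. Testing its equation with $\min(u,t)$ gives
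$$\sum_eJ_e\,\nabla u(e)\,\nabla\min(u,t)(e)\le t.$$
All the terms are nonnegative, and (5.2) follows. In view of Proposition 4.5 (ii), we may now assume that $|x-y|\ge16$.

*Step 2: a chain of shells.* Choose $n$ with $2^n\le|x-y|/4<2^{n+1}$. We partition the edges into sets $A_{-n},\dots,A_n$ by putting
$$A_{-n}=B(x,2),\qquad A_{-i}=B(x,2^{n-i+1})\setminus B(x,2^{n-i})\quad(0<i<n).$$
The sets $A_i$ with $i>0$ are defined in the same way around $y$, and $A_0$ is the rest. Let $1_i$ be the multiplication by the indicator of $A_i$. We claim that
$$\|1_iT_L1_l\|\le K\beta^{-1}2^{-(\nu+\alpha)|i-l|}. \tag{5.3}$$

If $f$ vanishes on $B(x,R)$, with $2\le R\le 2^n$, then $G_L\nabla^*f$ is $J$-harmonic in $B(x,R/2)$. By (3.3),
$$\|T_Lf\|_{B(x,R')}\le K(R'/R)^{\nu+\alpha}\|T_Lf\|_{B(x,R)}. \tag{5.4}$$
The same holds around $y$. Since $T_L$ is symmetric and has norm at most $1/\beta$, this proves (5.3) when $il\ge0$. If $i<0<l$, we use (5.4) around $x$, take the adjoint, and use it around $y$:
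$$\|1_iT_L1_l\|\le K2^{(\nu+\alpha)i}\,\|1_lT_L1_{B(x,2^n)}\|\le K\beta^{-1}2^{(\nu+\alpha)(i-l)}.$$

*Step 3: summing the series.* The norm
$$|\!|\!|M|\!|\!|=\max_i\sum_l2^{(\nu+\alpha/2)|i-l|}\,\|1_iM1_l\|$$
is submultiplicative. When $|i-l|\ge2$, the distance between $A_i$ and $A_l$ is at least $2^{|i-l|/2-1}$. So a matrix with $|M_{ee'}|\le e^{-|e-e'|}$ has $|\!|\!|M|\!|\!|\le K$. With (4.3) and (5.3), we obtain $|\!|\!|U_L''|\!|\!|\le K\delta$ and $|\!|\!|C_L|\!|\!|\le K\beta$. Proposition 4.5 (i) yields
$$\|1_iF''(a)1_l\|\le K\delta\,2^{-(\nu+\alpha/2)|i-l|}. \tag{5.5}$$

*Step 4: conclusion.* Write $i_\pm=\max(\pm i,0)$. Using (5.2) for $i\le0$, and (5.2) together with (3.3) around $y$ for $i>0$, we get the first of the two bounds
$$\|1_ij_x\|\le Kr^{-\nu}2^{-\nu i-\alpha i_+},\qquad\|1_lj_y\|\le Kr^{-\nu}2^{\nu l-\alpha l_-}.$$
The second follows by symmetry. Since $|i-l|+i_++l_-\ge\max(|i|,|l|)$, these bounds and (5.5) give
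$$|(1_ib,F''(a)1_lb')|\le K\delta\,r^{2-d}\,2^{-\frac\alpha2\max(|i|,|l|)}.$$
Summing over $i$ and $l$ proves (5.1).

For the last assertion we may assume that $R<2^n$. Then only the terms with $2^{\max(|i|,|l|)}\ge2^n/R$ are present. Their sum is at most $K\delta r^{2-d}(R/r)^{\alpha/4}$. ∎

### 5.2 From the phase to the spins

For $s,t\in[-1,1]$, let
$$\Psi(s,t)=\log\frac{\langle e^{i(s\vartheta_x+t\vartheta_y)}\rangle_L}{\langle e^{is\vartheta_x}\rangle_L\,\langle e^{it\vartheta_y}\rangle_L}.$$

**Proposition 5.2 (Two-point estimates for the phase).** *With $\varepsilon=\alpha^2/(8d)$, we have*
$$|\Psi(s,t)+st\,G_L(x,y)|\le K\delta|st|\,r^{2-d},\qquad|\Gamma_L(x,y)|\le Kr^{2-d}, \tag{5.6}$$
$$|\Psi(s,t)+st\,\Gamma_L(x,y)|\le K|st|\,r^{2-d-\varepsilon}, \tag{5.7}$$
$$|\Gamma_L(x,y)-\Gamma_L(x',y)|\le K\big(|x-x'|/r\big)^\varepsilon r^{2-d}\quad\text{if }|x-x'|\le r/2. \tag{5.8}$$

**Proof.** Put $I(a,a')=F(a+a')-F(a)-F(a')+F(0)$. By (4.4),
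$$\Psi(s,t)=-st\,G_L(x,y)+I(sj_x,tj_y).$$
For any flow $b$, the difference $I(a,a')-I(b,a')$ is an average of $(a-b,F''(\cdot)a')$. Taking $b=0$ and using (5.1) and (4.5), we obtain (5.6).

Next, let $R=r^{5/6}$, $b_x=j_x1_{B(x,R)^c}$ and $b_y=j_y1_{B(y,R)^c}$. We replace $j_x,j_y$ by $b_x,b_y$ in
$$\Psi(s,t)+st\,\Gamma_L(x,y)=I(sj_x,tj_y)-st\,(j_x,F''(0)j_y).$$
By Lemma 5.1, this costs at most $K|st|r^{2-d-\alpha/24}$. By (5.2), $b_x$ and $b_y$ have norm at most $KR^{-\nu}$ in $\ell^2$, hence in $\ell^q$. Proposition 4.5 (ii) then gives
$$|I(sb_x,tb_y)-st\,(b_x,F''(0)b_y)|\le K|st|R^{-3\nu}=K|st|\,r^{2-d-\nu/2}.$$
This proves (5.7).

For (5.8), put $\sigma=|x-x'|/r$. By (5.6), we may assume that $\sigma$ is positive and small. The required bound for $G_L$ follows from (3.2) and (5.2). For the second term in (4.5), take $R=\sigma^{\alpha/(2d)}r$. We remove from $j_x$ and $j_{x'}$ their parts in $B(x,R)\subset B(x',2R)$, and from $j_y$ its part in $B(y,R)$. By Lemma 5.1, this costs $K\sigma^\varepsilon r^{2-d}$.

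If $f$ vanishes on $B(x,R)$, then $(f,j_x-j_{x'})=u(x)-u(x')$, where $u=G_L\nabla^*Jf$ is $J$-harmonic in $B(x,R/2)$. So (3.2) gives
$$\|j_x-j_{x'}\|_{B(x,R)^c}\le K(\sigma r/R)^\alpha R^{-\nu}.$$
The remaining term is therefore at most $K(\sigma r/R)^\alpha R^{2-d}\le K\sigma^{\alpha/2}r^{2-d}$. ∎

**Proof of Theorem 3.2.** By (4.4), Proposition 4.5 (ii) and $F'(0)=0$, we have $\log m_x^L\ge-K/\beta-K\delta$. So $m_x^L\ge1/2$. Since the law of $\vartheta$ is even,
$$\langle\sin\theta_x\sin\theta_y\rangle_L=\tfrac12m_x^Lm_y^L\big(e^{\Psi(1,-1)}-e^{\Psi(1,1)}\big), \tag{5.9}$$
$$\langle\cos\theta_x\cos\theta_y\rangle_L=\tfrac12m_x^Lm_y^L\big(e^{\Psi(1,-1)}+e^{\Psi(1,1)}\big). \tag{5.10}$$
We insert (5.6) into (5.9) and let $L\to\infty$. By Proposition 3.1 (i), the error is at most $K\beta\delta\,G(x,y)$, which proves (3.4). In (5.10), the terms linear in $\Psi$ cancel up to the error in (5.7). The other terms are $O(r^{4-2d})$. This proves (3.5). ∎

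**Corollary 5.3 (Linearization of the spin).** *Let $X_x=\sin\theta_x-m_x^L\vartheta_x$. Then*
$$\big|\langle\sin\theta_x\sin\theta_y\rangle_L-m_x^Lm_y^L\Gamma_L(x,y)\big|+|\langle X_xX_y\rangle_L|\le Kr^{2-d-\varepsilon}.$$

**Proof.** The first term is bounded by (5.6), (5.7) and (5.9). We also have $\langle\sin\theta_x\,\vartheta_y\rangle_L=-m_x^L\partial_t\Psi(1,0)$. By (5.7), this equals $m_x^L\Gamma_L(x,y)+O(r^{2-d-\varepsilon})$. When $\langle X_xX_y\rangle_L$ is expanded, the four leading terms cancel. ∎

## 6 Homogenization

### 6.1 An elliptic equation for the covariance

Let $\mathcal X=L^2(\mathcal N;\ell^2(\mathcal E))$, $\eta_L=\eta_L^0$ and $H_L=U_L''(\eta_L)$. We define two operators on $\mathcal X$:
$$\mathcal A_L=\big(1-(J-D_L)\mathcal RH_L\big)^{-1}J,\qquad M_L=1-\frac{\mathcal A_L}{\Lambda\beta}.$$
The operator $\mathcal A_L$ is the conductance corrected by the vortices. Since $\|\mathcal A_L-J\|\le K\beta^2\delta$, we have $\|M_L\|\le1-1/(2\Lambda)$. For $\rho\in\ell^1(\mathbb Z^d)$, let $f_\rho=\nabla(\nabla^*\nabla)^{-1}\rho\in\ell^2(\mathcal E)$.

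**Proposition 6.1 (The covariance as an averaged Green function).** *We have*
$$(\rho',\Gamma_L\rho)=\frac1{\Lambda\beta}\sum_{n\ge0}\big(f_{\rho'},(\Pi_LM_L)^n\Pi_Lf_\rho\big)_{\mathcal X}. \tag{6.1}$$

**Proof.** Let $v$ solve $v=j_\rho+\mathcal RC_LH_Lv$. Put $h=\mathcal RH_Lv$ and $u=G_L\rho-G_L\nabla^*Jh$. By (4.7), $\mathsf Eh=F_L''(0)j_\rho$. So (4.5) reads
$$(\rho',\Gamma_L\rho)=\mathsf E(\rho',u)=(f_{\rho'},\nabla u)_{\mathcal X}.$$
The definition of $C_L$ gives $v=J\nabla u+(J-D_L)h$, that is, $v=\mathcal A_L\nabla u$. Since $\Pi_LC_L=0$, we also have $\Pi_Lv=\Pi_Lj_\rho=\Pi_Lf_\rho$. Hence
$$\Lambda\beta\,(1-\Pi_LM_L)\nabla u=\Pi_Lf_\rho,$$
and (6.1) follows. ∎

### 6.2 The two-scale limit

The medium is now ergodic. Let $\Omega$ be the product of the space of media with $\mathcal N$, with expectation $\mathbb E$ and spatial translations $\tau_x$. This action is ergodic, because the noise is independent from edge to edge. Let $\mathcal H=L^2(\Omega;\mathbb C^d)$. We identify $g\in\mathcal H$ with the stationary flow $(x,i)\mapsto g_i\circ\tau_x$, and we write
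$$\overline{\lim}=\limsup_{N\to\infty}\,\limsup_{L\to\infty}.$$

**Lemma 6.2 (Stationary approximation).** *There is $\eta\in\mathcal H$ such that, for almost every $J$,*
$$\overline{\lim}\;N^{-d}\sum_{e\in B(0,N)}\mathsf E|\eta_L(e)-\eta(e)|^2=0.$$

The proof is in Appendix B.1.

We use a version of strong stochastic two-scale convergence (compare [24]). Let $\mathcal S_0$ be the space of functions whose Fourier transform lies in $C_c^\infty(\mathbb R^d\setminus\{0\})$. An element of $L^2(\mathbb R^d;\mathcal H)$ is *simple* if it is a finite sum of products $\varphi\otimes g$, with $\varphi\in\mathcal S_0$ and $g\in\mathcal H$. We set
$$[\varphi\otimes g]_N(x,i)=N^{-d/2}\varphi(x/N)\,g_i\circ\tau_x,$$
and extend this notation by linearity. For simple $\mathbf g$ and $\mathbf g'$, the ergodic theorem for the medium gives
$$([\mathbf g]_N,[\mathbf g']_N)_{\mathcal X}\to(\mathbf g,\mathbf g')\quad\text{for almost every }J. \tag{6.2}$$

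We write $f_{N,L}\rightsquigarrow\mathbf f$ if there are simple $\mathbf g^m\to\mathbf f$ such that, for almost every $J$,
$$\overline{\lim}\,\|f_{N,L}-[\mathbf g^m]_N\|_{\mathcal X}\to0\quad\text{as }m\to\infty.$$
By (6.2), the choice of the sequence $\mathbf g^m$ is irrelevant, and inner products pass to the limit.

A uniformly bounded family $O_L$ of operators on $\mathcal X$ *has the limit* $\mathbf O$ if $f_{N,L}\rightsquigarrow\mathbf f$ implies $O_Lf_{N,L}\rightsquigarrow\mathbf O\mathbf f$. This property is preserved by sums, products and uniformly convergent series.

**Lemma 6.3 (Limits of the operators).** *(i) $M_L$ has a limit $\mathbf M$. It is a real operator acting on the factor $\mathcal H$ only, and its norm is at most $1-1/(2\Lambda)$.*

*(ii) $\Pi_L$ has a limit. After Fourier transform in $\mathbb R^d$, this limit acts at frequency $p$ as $P_p+\Pi_\Omega$. Here $P_p$ is the orthogonal projection of $\mathcal H$ onto the constant vector $p$. The operator $\Pi_\Omega$ is a real orthogonal projection, independent of $p$, whose range is orthogonal to the constants.*

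The proof is in Appendix B.2.

**Definition 6.4 (Stiffness).** *For $p\in\mathbb R^d$, let $w_p=(1-\Pi_\Omega\mathbf M)^{-1}p\in\mathcal H$. The symmetric matrix $\kappa$ is defined by*
$$p\cdot\kappa p=\Lambda\beta\;p\cdot\mathbb E\big[(1-\mathbf M)w_p\big].$$

The flow $w_p-p$ lies in the range of $\Pi_\Omega$, and $\Pi_\Omega(1-\mathbf M)w_p=0$. Therefore
$$p\cdot\kappa p=\Lambda\beta\,(w_p,(1-\mathbf M)w_p)\ge\tfrac\beta2|p|^2.$$

**Proposition 6.5 (Homogenized covariance).** *For almost every $J$ and all real Schwartz functions $\varphi,\psi$,*
$$\overline{\lim}\,\big|(\psi_N,\Gamma_L\varphi_N)-(\psi,G_\kappa*\varphi)\big|=0. \tag{6.3}$$
*Moreover, $\kappa\le\kappa_0\le(1+K\beta\delta)\kappa$.*

**Proof.** First let $\varphi,\psi\in\mathcal S_0$. By Plancherel's formula, $f_{\varphi_N}\rightsquigarrow\mathbf f_\varphi$, where $\hat{\mathbf f}_\varphi(p)=ip\,\hat\varphi(p)/|p|^2$. By Lemma 6.3, the right-hand side of (6.1) tends to $(\mathbf f_\psi,\mathbf w)$, where
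$$\Lambda\beta\big(1-(P_p+\Pi_\Omega)\mathbf M\big)\hat{\mathbf w}(p)=\hat{\mathbf f}_\varphi(p).$$
By Definition 6.4,
$$\Lambda\beta\big(1-(P_p+\Pi_\Omega)\mathbf M\big)w_p=\Lambda\beta\,(p-P_p\mathbf Mw_p)=\frac{p\cdot\kappa p}{|p|^2}\,p.$$
So $\hat{\mathbf w}(p)=i\hat\varphi(p)\,w_p/(p\cdot\kappa p)$. Since $\mathbb Ew_p=p$, we find
$$(\mathbf f_\psi,\mathbf w)=\frac1{(2\pi)^d}\int\frac{\overline{\hat\psi(p)}\,\hat\varphi(p)}{p\cdot\kappa p}\,dp.$$
This is (6.3). It holds almost surely for all pairs in a countable subset of $\mathcal S_0$ which is dense in $\dot H^{-1}(\mathbb R^d)$.

By Propositions 4.4 and 4.5, and since $\|j_\rho\|^2\le\Lambda\beta(\rho,G_L\rho)$, we have as quadratic forms
$$G_L\le\Gamma_L\le(1+K\beta\delta)G_L. \tag{6.4}$$
In particular, $(\varphi_N,\Gamma_L\varphi_N)\le K\|f_{\varphi_N}\|^2$. For a Schwartz function $\varphi$, the norm $\|f_{\varphi_N}\|$ tends to $\|\varphi\|_{\dot H^{-1}}$. So (6.3) extends to Schwartz functions by density. Passing to the limit in (6.4) gives the comparison with $\kappa_0$. ∎

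### 6.3 Proof of Theorem 3.3

We fix a medium for which (6.3) holds and for which $m_{\lfloor NX\rfloor}-\bar m\to0$ weakly-$*$ in $L^\infty(\mathbb R^d)$. By the ergodic theorem, almost every medium has these properties.

(i) Let $L=L_N$ be any sequence that grows fast enough, and consider the kernels
$$N^{d-2}\,\Gamma_L(\lfloor NX\rfloor,\lfloor NY\rfloor).$$
On compact sets, they are bounded by $K|X-Y|^{2-d}$, by (5.6). They are asymptotically equicontinuous away from the diagonal, by (5.8) and symmetry. Their weak limit is $G_\kappa(X-Y)$, by (6.3). By the Arzelà–Ascoli theorem they converge locally uniformly away from the diagonal, and hence also in $L^1_{\rm loc}(\mathbb R^{2d})$.

Take $N=\lceil|x-y|\rceil$. If $|x|+|y|\le M|x-y|$, the pair $(x/N,y/N)$ stays in a compact set away from the diagonal. Corollary 5.3 and the bound $m_x\ge1/2$ then give the first formula. The second follows from (3.5).

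(ii) In finite volume, we write
$$\sum_x\varphi_N(x)\sin\theta_x=\bar m\,(\varphi_N,\vartheta)+\sum_x\varphi_N(x)(m_x^L-\bar m)\vartheta_x+\sum_x\varphi_N(x)X_x.$$
All three terms are centered. We let $L\to\infty$ and then $N\to\infty$. By Corollary 5.3, the last term has variance at most $KN^{-\varepsilon}$. The variance of the second term tends to $0$, because the rescaled kernels converge in $L^1_{\rm loc}$ and $m_{\lfloor NX\rfloor}-\bar m$ converges weakly-$*$ to $0$.

It remains to treat the first term. With $j=j_{\varphi_N}$, formula (4.4) and Proposition 4.5 (ii) give
$$\Big|\log\langle e^{it(\varphi_N,\vartheta)}\rangle_L+\frac{t^2}2(\varphi_N,\Gamma_L\varphi_N)\Big|\le K|t|^3\|j\|^2\|j\|_q.$$
Since $j=JT_Lf_{\varphi_N}$, the right-hand side is at most $K|t|^3\|f_{\varphi_N}\|^2\|f_{\varphi_N}\|_q$. The norm $\|f_{\varphi_N}\|$ is bounded. The gradient of the Green function of $\nabla^*\nabla$ is $O((1+|x|)^{1-d})$, so $\|f_{\varphi_N}\|_\infty=O(N^{-d/2})$. As $q>2$, it follows that $\|f_{\varphi_N}\|_q\to0$. Together with (6.3), this shows that
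$$\Big\langle\exp\Big(it\sum_x\varphi_N(x)\sin\theta_x\Big)\Big\rangle\to\exp\Big(-\frac{t^2}2\,\bar m^2\,(\varphi,G_\kappa*\varphi)\Big).$$
The bounds on $\kappa$ were obtained in Proposition 6.5. ∎

## 7 Conclusion

We have justified spin-wave theory for the low-temperature Villain model in inhomogeneous media of dimension at least three. The order of decay of the transverse correlation is the same in every medium of bounded contrast. Ergodicity is needed only to identify the limit, which is a Gaussian free field with a deterministic stiffness.

Three extensions are not covered by our proof. The first is the cosine interaction, for which the phase is no longer Gaussian given the vortices. The second is the case of couplings that may vanish, as on a percolation cluster. There, both the core energy of the vortices and the uniform estimate (3.3) are lost. The third is the whole ordered phase, since Lemma 4.3 requires a low temperature.

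## Appendix A: Auxiliary results of Section 4 on vortices

### A.1 Proof of Lemma 4.1

On an open lattice interval, a $0$-form is a function of the interior vertices and a $1$-form is a function of the edges. Let $\mathsf d$ be the gradient with zero boundary values. For a $1$-form $f$, let $\mathsf hf(x)$ be the sum of $f$ over the edges to the left of $x$. Let $\mathsf pf$ be the total sum of $f$, placed on the last edge. Both maps vanish on $0$-forms. Then $\mathsf{dh}+\mathsf{hd}=1-\mathsf p$.

The forms supported in an open lattice box make up the tensor product of $d$ such complexes. With the usual signs, the operator
$$\mathsf H=\sum_{i=1}^d\mathsf p^{\otimes(i-1)}\otimes\mathsf h\otimes1^{\otimes(d-i)}$$
satisfies $\mathsf{dH}+\mathsf{Hd}=1-\mathsf p^{\otimes d}$. The operator $\mathsf p^{\otimes d}$ vanishes in all degrees below $d$, so in degrees $1$ and $2$. Thus $\mathsf H$ maps a closed integer form of degree $1$ or $2$ to an integer primitive. Each of its $d$ terms has entries in $\{0,\pm1\}$.

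For (i), we take $k_\gamma=\mathsf H\gamma$ in the smallest open box that contains the support of $\gamma$. For (ii), we take $n=\mathsf Hk$ in $Q_L$. Uniqueness holds because $\nabla$ is injective on $\mathbb Z^{V_L}$. ∎

### A.2 Proof of Lemma 4.3

Two vortices are incompatible, written $\gamma\not\sim\gamma'$, if their supports meet or are adjacent. The sum (4.2) is the partition function of compatible families of vortices in $Q_L$. The weights are $z_\gamma e^{2\pi i(k_\gamma,\eta)}$, where
$$z_\gamma=e^{-2c_1\beta\|\gamma\|^2}\le e^{-2c_1\beta|\gamma|},\qquad c_1=\frac{\pi^2}{4d}.$$

We use the cluster expansion in the following form [18, 22]. Suppose that weights $a_\gamma$ satisfy
$$\sum_{\gamma'\not\sim\gamma}|a_{\gamma'}|e^{|\gamma'|}\le|\gamma|\quad\text{for every }\gamma.$$
Then the partition function is the exponential of $\sum_X\phi(X)\prod_{\gamma\in X}a_\gamma$. The sum runs over clusters, that is, finite multisets whose incompatibility graph is connected, and $\phi(X)$ is a real combinatorial coefficient. Moreover, the terms whose cluster is incompatible with a given $\gamma$ have total absolute value at most $|\gamma|$.

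There are at most $K^n$ vortices with $|\gamma|=n$ through a given plaquette. So for large $\beta$ the criterion holds for all weights with $|a_\gamma|\le z_\gamma e^{c_1\beta|\gamma|}$. Put
$$c_X=\phi(X)\prod_{\gamma\in X}z_\gamma,\qquad|X|=\sum_{\gamma\in X}|\gamma|,\qquad k_X=\sum_{\gamma\in X}k_\gamma.$$
Every plaquette belongs to an elementary vortex $\operatorname{curl}1_e$. Hence the sum of $|c_X|e^{c_1\beta|X|}$ over the clusters through a given plaquette is at most $K$. Pairing $X$ with $-X$, we obtain (4.2) with
$$U_L(\eta)=\sum_{X\subset Q_L}c_X\cos\big(2\pi(k_X,\eta)\big).$$

By Lemma 4.1, $k_X$ is supported within distance $K|X|$ of any plaquette of $X$, and $\|k_X\|_1\le K|X|^{d+1}$. Therefore, for large $\beta$,
$$\sum_{X:\;k_X(e)k_X(e')\ne0}|c_X|\,\big(2\pi\|k_X\|_1\big)^3\le K\sum_{n\ge\max(1,\,c|e-e'|)}n^{4d+3}e^{-c_1\beta n}\le\delta e^{-|e-e'|}.$$
Here $X$ runs over all the clusters of $\mathbb Z^d$. This estimate gives the bounds on the derivatives of $U_L$. It also gives the uniform convergence of their entries to the corresponding sums over all clusters, and these sums commute with translations. ∎

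## Appendix B: Auxiliary results of Section 6 on homogenization

### B.1 Proof of Lemma 6.2

The projections $\Pi_L$ increase to the projection $\Pi$ onto the closure of the gradients. By (3.1), $C_L$ converges strongly to an operator $C$, which depends covariantly on $J$. The square roots also converge strongly. So $\xi_L(e)$ converges in $L^2(\mathcal N)$ to $\xi(e)=(C^{1/2}1_e,\zeta_0)$.

*Truncation of $C$.* For an integer $\ell\ge4$, put
$$C^\ell_{ee'}=\chi_\ell(e-e')\,C_{ee'},\qquad\chi_\ell(z)=\prod_i(1-|z_i|/\ell)_+.$$
The function $\chi_\ell$ is the Fourier transform of a probability measure, so $\|C^\ell\|\le\|C\|$. Applying (5.4) around $e$, taking the adjoint and letting $L\to\infty$, we get $\|C1_e\|_{B(e,R)^c}\le K\beta R^{-\nu}$. Splitting at $R=\sqrt\ell$, we deduce that
$$\sup_e\|(C-C^\ell)1_e\|\le\varepsilon_\ell:=K\beta\,\ell^{-1/4}.$$

*The truncated equation.* For $z\in\mathbb Z^d$, consider the norm
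$$[\![f]\!]_z^2=\sum_ee^{-2|e-z|/\ell}\,\mathsf E|f(e)|^2.$$
Cut $\mathbb Z^d$ into cubes of side $\ell$. The operator $C^\ell$ couples only neighboring cubes, on which the weight varies by a bounded factor. So $C^\ell$ has norm at most $K\beta$ for $[\![\cdot]\!]_z$. By (4.3), $U'$ is $K\delta$-Lipschitz for this norm. Thus $\mathcal RC^\ell U'$ is a $\frac12$-contraction, and the equation
$$\eta^{(\ell)}=\xi+\mathcal RC^\ell U'(\eta^{(\ell)})$$
has a unique solution with bounded second moments. Its Picard iterates starting from $\xi$ are stationary, so it defines an element of $\mathcal H$.

*Comparison.* The flow $\eta_L$ solves the same equation with the additional term
$$\mathrm{err}=\xi_L-\xi+\mathcal R(C_L-C^\ell)U_L'(\eta_L)+\mathcal RC^\ell(U_L'-U')(\eta_L).$$
Since $U_L$ is even, $U_L'(\eta_L)$ is centered. The Brascamp–Lieb inequality [5] for the potential (4.8) gives, for every deterministic flow $f$,
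$$\mathsf E\,(f,U_L'(\eta_L))^2\le2\,\mathsf E\|C_L^{1/2}U_L''(\eta_L)f\|^2\le\|f\|^2.$$
We take $f=(C_L-C^\ell)1_e$ and use Lemma 4.3. For fixed $\ell$, we find that $\mathsf E|\mathrm{err}(e)|^2$ is bounded uniformly in $e$ and $L$, and that its upper limit as $L\to\infty$ is at most $\varepsilon_\ell^2$. The contraction property then yields
$$\limsup_{L\to\infty}\,[\![\eta_L-\eta^{(\ell)}]\!]_z^2\le K\ell^d\varepsilon_\ell^2.$$
Covering $B(0,N)$ by $K(N/\ell)^d$ balls of radius $\ell$, we obtain
$$\overline{\lim}\;N^{-d}\sum_{e\in B(0,N)}\mathsf E|\eta_L(e)-\eta^{(\ell)}(e)|^2\le K\varepsilon_\ell^2. \tag{B.1}$$
By the triangle inequality and the ergodic theorem, $(\eta^{(\ell)})$ is a Cauchy sequence in $\mathcal H$. Let $\eta$ be its limit. The lemma follows from (B.1) and the ergodic theorem applied to $\mathsf E|\eta^{(\ell)}-\eta|^2$, by letting $\ell\to\infty$. ∎

### B.2 Proof of Lemma 6.3

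By density and uniform boundedness, it is enough to test the operators on $[\varphi\otimes g]_N$, with $g$ in a total subset of $\mathcal H$.

*Operators with summable kernels.* Let $O$ have a stationary random kernel with $|O_{ee'}|\le t(e-e')$, where $t$ is deterministic and summable. Then $O$ acts on stationary flows, hence on $\mathcal H$. If $g$ is bounded,
$$\big\|O[\varphi\otimes g]_N-[\varphi\otimes Og]_N\big\|_{\mathcal X}\le K_\varphi\|g\|_\infty\sum_zt(z)\min(1,|z|/N)\to0.$$
So the limit of $O$ is its action on $\mathcal H$.

(i) This applies to $J$, to $\operatorname{curl}^*\operatorname{curl}$ and to $H=U''(\eta)$. The operators $D_L$ converge strongly to a multiple of $\operatorname{curl}^*\operatorname{curl}$. The operator $\mathcal R$ commutes with spatial translations, so $\mathcal R[\varphi\otimes g]_N=[\varphi\otimes\mathcal Rg]_N$.

The entries of $H_L$ and $H$ are bounded by $\delta e^{-|e-e'|}$. By Lemma 4.3, each $U''_{ee'}$ is a uniform limit of Lipschitz functions of finitely many coordinates, and these approximations can be translated along with $(e,e')$. Hence Lemma 6.2 gives, for bounded $g$,
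$$\overline{\lim}\,\big\|(H_L-H)[\varphi\otimes g]_N\big\|_{\mathcal X}=0.$$
Now $M_L$ is a uniformly convergent series of products of $J$, $D_L$, $\mathcal R$ and $H_L$. It therefore has a real limit $\mathbf M$ acting on $\mathcal H$. The bound on its norm is inherited through (6.2).

(ii) Since $L\to\infty$ first, we may replace $\Pi_L$ by $\Pi$. This is a Fourier multiplier. Its symbol $\pi(p)$ is an orthogonal projection which is smooth on the torus away from $0$, and $\pi(p/N)\to p\otimes p/|p|^2$ locally uniformly for $p\ne0$. We set $\pi(0)=0$ and define $\Pi_\Omega$ by applying $\pi$ to the spectral resolution of the translations on $\mathcal H$. It is a real orthogonal projection which vanishes on the constants.

If $g$ is constant, the lattice Fourier transform of $[\varphi\otimes g]_N$ is $N^{d/2}\hat\varphi(Np)g$ for large $N$. Plancherel's formula shows that $\Pi$ acts in the limit as $P_p$.

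By ergodicity, the elements $g$ whose spectrum avoids a neighborhood of $0$ are dense in the orthogonal complement of the constants. For such a $g$, choose a smooth multiplier $\chi$ which vanishes near $0$ and satisfies $\chi g=g$. Both $\chi$ and $\Pi\chi$ have summable kernels. Hence
$$(1-\chi)[\varphi\otimes g]_N\rightsquigarrow0,\qquad\Pi\chi[\varphi\otimes g]_N\rightsquigarrow\varphi\otimes\Pi_\Omega g.$$
So $\Pi$ acts on these elements as $\Pi_\Omega$, which completes the proof. ∎
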